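\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\sC}{\mathsf C}
\newcommand{\sH}{\mathsf H}
\newcommand{\sT}{\mathsf T}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Sharp inequalities on flag manifolds]{Sharp log Sobolev and Hardy--Littlewood--Sobolev inequalities on flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We extend Beckner's conformally invariant logarithmic Sobolev inequality, with its sharp constant and all its optimizers, from the sphere to the full flag manifold of an arbitrary real semisimple Lie group. We do the same for Lieb's sharp Hardy--Littlewood--Sobolev inequality in the range of the complementary series. Both results rest on a sharp Brascamp--Lieb inequality on flag manifolds, which also gives the norm and the optimizers of the Radon transform between any two generalized Grassmannians of a simple group. Its proof uses harmonic functions on the symmetric space and requires neither rearrangements nor an a priori bound.
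\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Our starting point is Beckner's inequality \cite{Be92,Be97}
\begin{equation}\label{beckner}
\iint_{\Sph^n\times\Sph^n}\frac{|v(\omega)-v(\eta)|^2}{|\omega-\eta|^n}\,d\omega\,d\eta\ \ge\ \frac{4\pi^{n/2}}{n\Gamma(n/2)}\int_{\Sph^n}v^2\ln\frac{v^2|\Sph^n|}{\|v\|_2^2}\,d\omega ,
\end{equation}
a limiting case of Lieb's sharp Hardy--Littlewood--Sobolev (HLS) inequality \cite{Lieb}. Both inequalities are invariant under $SO(n+1,1)$, and their optimizers form the orbit of the constants. Frank, K\"onig and Tang \cite{FKT} showed that the Euler--Lagrange equation of \eqref{beckner} has no further nonnegative solutions of finite energy. Sharp analogues of the two inequalities are known for the other simple Lie groups of real rank one. We prove them for semisimple groups of every rank.

Let $G=KAN$ be a connected, noncompact, semisimple Lie group with finite center, and write $g\in Ke^{H(g)}N$ with $H(g)\in\fa$. Let $P=MAN$ be the minimal parabolic subgroup and $S$ the set of simple restricted roots. Each $I\subset S$ determines a parabolic subgroup $P_I\supset P$, whose Levi factor has simple roots $I$, and a flag manifold $X_I=G/P_I$. We equip $X_I$ with its $K$-invariant probability measure and put $X=G/P$.

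Let $\rho^I$ be half the sum of the positive roots $\beta$ in the span of $I$, counted with their multiplicities $m_\beta$. We set $\rho=\rho^S$ and $\rho_I=\rho-\rho^I$, and we write $\alpha$ for $\{\alpha\}$ in indices. The optimizers will be powers of the Poisson kernels
\[
\Pi^\lambda_z(x)=e^{-2\lambda(H(g^{-1}k))},\qquad \Pi_z=\Pi_z^\rho,\qquad z=gK,\quad x=kP,\quad k\in K,\quad\lambda\in\fa^* .
\]

Let $w_0,w_\alpha\in K$ represent the longest element of the Weyl group $W$ and the reflection $s_\alpha$ in $\alpha\in S$. Almost every pair of points of $X$ is of the form $(gP,gw_0P)$. Two distinct points in the same fiber of $X\to X_\alpha$ are of the form $(gP,gw_\alpha P)$. We define symmetric, $K$-invariant functions of such pairs by
\[
d(gP,gw_0P)=e^{-\rho(H(g)+H(gw_0))},\qquad d_\alpha(gP,gw_\alpha P)=e^{-\rho^\alpha(H(g)+H(gw_\alpha))}.
\]
On $\Sph^n$ both are equal to $(|\omega-\eta|/2)^n$.

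We write $\iint_\alpha$ for the integral over $x\in X$ and over $y$ in the fiber of $X\to X_\alpha$ through $x$, with respect to the invariant probability measures. Define positive numbers $c_\alpha$ and $\gamma_\alpha$ by
\[
\rho=\sum_{\alpha\in S}c_\alpha\rho^\alpha,\qquad \gamma_\alpha=\lim_{\tau\to0+}\tau\iint_\alpha d_\alpha^{\tau-1},
\]
and put
\[
\cE[u]=\sum_{\alpha\in S}c_\alpha\,\cE_\alpha[u],\qquad \cE_\alpha[u]=\frac1{2\gamma_\alpha}\iint_\alpha\frac{|u(x)-u(y)|^2}{d_\alpha(x,y)} .
\]
The following theorem reduces to \eqref{beckner} when $X=\Sph^n$.

\begin{theorem}\label{thm:ls}
For every real $u\in L^2(X)$,
\begin{equation}\label{ls}
\cE[u]\ge\int_X u^2\ln\frac{u^2}{\|u\|_2^2}.
\end{equation}
If $\cE[u]<\infty$, then equality holds if and only if $u=c\,\Pi_z^{1/2}$ for some $c\in\R$ and $z\in G/K$.
\end{theorem}

For the HLS inequality we set
\[
\tau_\alpha^*=\min\Big\{1,\frac{m_\alpha+2}{m_\alpha+2m_{2\alpha}}\Big\},\qquad
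t_G=\min_{\alpha\in S,\ w\in W}\ \tau_\alpha^*\,\frac{\langle\rho,\alpha\rangle}{|\langle w\rho,\alpha\rangle|}.
\]

\begin{theorem}\label{thm:hls}
Let $0<t<t_G$ and $p=2/(1+t)$. For all nonnegative $f,h\in L^p(X)$,
\begin{equation}\label{hls}
\iint_{X\times X}\frac{f(x)\,h(y)}{d(x,y)^{1-t}}\,dx\,dy\le \mathbf c(t\rho)\,\|f\|_p\|h\|_p ,
\end{equation}
where $\mathbf c(t\rho)=\iint d^{t-1}$ is the value of Harish-Chandra's $\mathbf c$-function at $t\rho$. If $f,h\not\equiv0$, then equality holds if and only if $f$ and $h$ are multiples of $\Pi_z^{1/p}$ for the same $z\in G/K$.
\end{theorem}

By Kostant's results in rank one \cite{Ko} and the factorization \eqref{factor} below, $(0,t_G)$ is the largest interval starting at $0$ on which the left side of \eqref{hls} is positive definite. It is then the inner product of a complementary series representation. For a split or complex simple group, $1/t_G$ is the Coxeter number minus one.

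For example, if $G=SL(n,\R)$, then $X$ consists of the complete flags $x=(x_1\subset\dots\subset x_{n-1})$ in $\R^n$ and $t_G=1/(n-1)$. Let $[x_k,y_{n-k}]$ be the volume spanned by orthonormal bases of these two subspaces. Then
\[
d(x,y)=\prod_{k=1}^{n-1}[x_k,y_{n-k}],\qquad
\mathbf c(t\rho)=\prod_{k=1}^{n-1}\left(\frac{\Gamma(\frac{kt}2)\,\Gamma(\frac{k+1}2)}{\Gamma(\frac{kt+1}2)\,\Gamma(\frac k2)}\right)^{n-k}.
\]

The main ingredient in both theorems is an inequality that has no counterpart in rank one.

\begin{theorem}\label{thm:bl}
Let $J\subset I_j\subset S$ and $a_j>0$ for $j=1,\dots,m$, and assume that
\begin{equation}\label{balance}
\sum_j a_j\rho_{I_j}=\rho_J .
\end{equation}
Then all nonnegative $f_j\in L^1(X_{I_j})$, viewed as functions on $X_J$, satisfy
\begin{equation}\label{bl}
\int_{X_J}\prod_j f_j^{a_j}\le\prod_j\Big(\int_{X_{I_j}}f_j\Big)^{a_j}.
\end{equation}
Assume in addition that $G$ is simple and that $J\ne I_j\ne S$ and $f_j\not\equiv0$ for all $j$. Then equality holds if and only if there is a $z\in G/K$ such that each $f_j$ is a multiple of $\Pi_z^{\rho_{I_j}}$.
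\end{theorem}

Condition \eqref{balance} says that \eqref{bl} is invariant under $G$. It can always be met for two distinct maximal parabolic subgroups and $J=I_1\cap I_2$. In that case \eqref{bl} is the sharp bound for the Radon transform from $X_{I_1}$ to $X_{I_2}$. We give two examples.

Let $f$ be a function on the Grassmannian of $j$-planes in $\mathbb F^n$, where $\mathbb F=\R,\mathbb C$ or $\mathbb H$. For a $k$-plane $V$, let $Rf(V)$ be the mean of $f$ over the $j$-planes in $V$. Then $a_1=k/n$ and $a_2=1-j/n$, so
\begin{equation}\label{grass}
\|Rf\|_{n/j}\le\|f\|_{n/k}\qquad\text{for all }1\le j<k<n .
\end{equation}

For $G=SO_0(n+1,2)$ with $n\ge2$, the two manifolds consist of the points and the light rays of compactified Minkowski space, and $a_1=2/(n+1)$, $a_2=1-1/n$. In flat coordinates, the light ray transform $Lf(y,\theta)=\int_\R f(s,y+s\theta)\,ds$ therefore obeys the sharp bound
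\[
\|Lf\|_{L^n(\R^n\times\Sph^{n-1})}\le\frac{\pi\,(|\Sph^n||\Sph^{n-1}|)^{1/n}}{(\pi|\Sph^n|)^{2/(n+1)}}\,\|f\|_{L^{(n+1)/2}(\R^{1+n})}.
\]
The nonnegative optimizers are the multiples of the conformal images of $((1+|x|^2-s^2)^2+4s^2)^{-1}$.

\subsection{Background}

The link between sharp Sobolev inequalities and the complementary series was emphasized by Branson \cite{Br}; see also \cite{BFM}. In real rank one, Theorem \ref{thm:hls} is due to Lieb \cite{Lieb} for the round sphere, to Frank and Lieb \cite{FL} for the CR sphere, and to Christ, Liu and Zhang \cite{CLZ1,CLZ2} for the quaternionic and octonionic spheres. We use these results in the proofs of Theorems \ref{thm:ls} and \ref{thm:hls}. Recent work on classification and stability, such as \cite{Li,Lin,CW}, also concerns rank one. We are not aware of an earlier sharp log Sobolev or HLS inequality on the full flag manifold of a simple group of higher rank.

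The method of \cite{FL} needs the existence of an optimizer and the explicit eigenvalues of the operator. Neither is readily available in higher rank. Maximizing sequences may concentrate along submanifolds at several different scales, and the $K$-types in $L^2(X)$ occur with multiplicities.

For $j=1$, inequality \eqref{grass} goes back to Busemann and Straus \cite{BS} and Grinberg \cite{Gr}. Its affine form is the sharp endpoint bound for the $k$-plane transform, which was obtained, together with all optimizers, by Christ \cite{Ch}, Drouot \cite{Dr} and Flock \cite{Fl}. These proofs use symmetrization. For the case $j>1$ and related conjectures see Rubin \cite{Ru}, for other results on flags in $\R^n$ see \cite{FT,DPP}, and for non-sharp bounds on the light ray transform see Wolff \cite{Wo}. Brascamp--Lieb inequalities on compact homogeneous spaces, with other exponents, were derived by heat flow in \cite{CLL,BCLM}.

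Here is the idea of the proof of Theorem \ref{thm:bl}. The group acts on probability densities in two ways, by push-forward and by composition. The first action preserves the inequality and forces a minimizer of a subcritical problem to have vanishing center of mass. Under the second action, every integral of a local expression becomes a harmonic function on $G/K$. We add a logarithmic penalty which guarantees that minimizers exist and which is strictly superharmonic. The error that it causes in the center of mass enters only quadratically. Minimizers are therefore constant, and we can move from trivial exponents to the critical ones in small steps.

Several ingredients are borrowed. Combining a center of mass condition with the second variation is the strategy of \cite{FL}, and obtaining that condition from a subcritical problem is due to Hang and Wang \cite{HW}. Summing second variations over conformal vector fields goes back to Lawson and Simons \cite{LS}. The duality between Brascamp--Lieb and entropy inequalities is that of \cite{CLL,CC}, and Lemma \ref{lem:bony} adapts Bony's maximum principle \cite{Bo}. Estimating intertwining operators through their rank one factors is classical; see \cite{Co}.

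We do not treat the range $t_G\le t<1$, and we do not classify solutions of the Euler--Lagrange equations other than optimizers.

\subsection{Notation}

Let $\mathfrak g=\mathfrak k\oplus\fp$ be the Cartan decomposition. The Killing form identifies $\fa^*$ with $\fa$ and defines the metric on $G/K$. The tangent space at $o=eK$ is $\fp$, and $k\cdot Y$ denotes the adjoint action of $K$ on it. The operators $\nabla$ and $\Delta$ always act on $z\in G/K$. We have $\fp=\fa\oplus\bigoplus_{\beta>0}\fp_\beta$ with $\fp_\beta=\fp\cap(\mathfrak g_\beta+\mathfrak g_{-\beta})$. We let $\fp_I$ be the sum of $\fa$ and of the $\fp_\beta$ with $\beta$ in the span of $I$.

Put $K_I=K\cap P_I$, so that $X_I=K/K_I$. Functions on $X_I$ are regarded as functions on $X$ and on $K$, and $E_I$ denotes the average over the fibers of $X\to X_I$. In the setting of Theorem \ref{thm:bl} we write $E_j=E_{I_j}$ and $a=\sum_j a_j$.

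A \emph{density} on a probability space is a nonnegative function $F$ of integral one. Its entropy is $D(F)=\int F\ln F$. We often use Gibbs' inequality
\begin{equation}\label{gibbs}
\int F\ln h\le D(F)+\ln\int h,\qquad h\ge0 .
\end{equation}

\section{Preliminaries}

This section describes how our functionals transform under $G$ and introduces the penalty. The structure theory that we use can be found in \cite{He,Kn}.

\subsection{Invariance}

The vector $\rho^I$ is a combination of the roots in $I$ with positive coefficients, and
\begin{equation}\label{roots}
\langle\rho^I,\alpha\rangle=\langle\rho,\alpha\rangle>0\quad(\alpha\in I),\qquad \langle\rho^I,\alpha\rangle\le0\quad(\alpha\in S\setminus I).
\end{equation}
In particular, $\rho_I\perp I$. For $J\subset I$, the fibers of $X_J\to X_I$ are connected. Each is identified, by an element of $K$, with the flag manifold of type $J$ of a semisimple subgroup with simple roots $I$ and half sum $\rho^I$.

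The kernel $\Pi^{\rho_I}_{gK}$ is a function on $X_I$, namely the Jacobian of $g^{-1}$. Hence a function $f$ on $X_I$ satisfies
\begin{equation}\label{poisson}
\int f\circ g=\int f\,\Pi_{gK}^{\rho_I}=\int f\,\Pi_{gK}.
\end{equation}
The cocycle identity
\begin{equation}\label{cocycle}
\Pi^\lambda_{gz}(gx)=\Pi^\lambda_z(x)\big/\Pi^\lambda_{g^{-1}K}(x)
\end{equation}
shows that the derivatives of $\ln\Pi^\lambda_z(x)$ in $z$ are $G$-equivariant. At $z=o$ and $x=kP$ they are
\begin{equation}\label{derivatives}
\nabla\ln\Pi^\lambda=2\,k\cdot\lambda,\qquad \nabla^2\ln\Pi^\lambda=-2\sum_{\beta>0}\langle\lambda,\beta\rangle\operatorname{pr}_{k\cdot\fp_\beta},
\end{equation}
where $\operatorname{pr}$ denotes orthogonal projection. Thus $\Delta\Pi^\lambda=4\langle\lambda,\lambda-\rho\rangle\Pi^\lambda$, and \eqref{poisson} is a \emph{harmonic} function of $gK$. We also obtain, at $z=o$, $x=kP$ and $y=k'P$,
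\begin{equation}\label{mean}
\Delta\sqrt{\Pi^\lambda(x)\Pi^\lambda(y)}=4\langle\lambda,\lambda-\rho\rangle-|k\cdot\lambda-k'\cdot\lambda|^2 .
\end{equation}

The push-forward of a density $F$ on $X_J$ is $F^g=(F\circ g^{-1})\,\Pi_{gK}^{\rho_J}$. Push-forwards commute with the projections $X_J\to X_I$. Hence, if $D(F)<\infty$ and $J\subset I$,
\begin{equation}\label{enttrans}
D(E_IF^g)=D(E_IF)-\int F\ln\Pi^{\rho_I}_{g^{-1}K}.
\end{equation}
We call $F$ \emph{centered} if $\int F\,\nabla\Pi_z^{\rho_J}=0$ at $z=o$.

\begin{lemma}\label{lem:center}
Assume that $J=\emptyset$, or that $G$ is simple and $J\neq S$. For every density $F$ on $X_J$, the function $z\mapsto\int F\ln\Pi_z^{\rho_J}$ attains its maximum. Consequently, $F^g$ is centered for some $g\in G$.
\end{lemma}

\begin{proof}
All coefficients of $\rho_J$ in the basis $S$ are positive, so $\rho_J(Y)\ge c|Y|$ for dominant $Y\in\fa$. Write $z=k'e^{-Y}K$ with $Y$ dominant. The function in question equals $-2\int_K F(k'k)\,\rho_J(H(e^Yk))\,dk$. We always have $|H(e^Yk)|\le|Y|$. Almost every $kP$ is of the form $\bar nP$ with $\bar n$ in the group $\bar N$ opposite to $N$, and then
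\[
H(e^Yk)=Y+H(e^Y\bar ne^{-Y})-H(\bar n).
\]
The last two terms are bounded when $\bar n$ stays in a compact set. A large compact set carries almost all the mass of $F(k'\cdot)$, uniformly in $k'$. So the function tends to $-\infty$ as $|Y|\to\infty$. If $g$ maps a maximum point to $o$, then $F^g$ is centered by \eqref{cocycle}.
\end{proof}

Next, let $\alpha\in S$. The Jacobian of $g$ along the fibers of $X\to X_\alpha$ is $\omega=\Pi^{\rho^\alpha}_{g^{-1}K}$, and the definition of $d_\alpha$ gives
\begin{equation}\label{dtrans}
d_\alpha(gx,gy)=d_\alpha(x,y)\sqrt{\omega(x)\omega(y)}.
\end{equation}
The same formula holds for $d$, with $\rho$ in place of $\rho^\alpha$. Since $\Pi^{\rho_\alpha}$ is constant on the fibers, a change of variables yields, for $\tau\in\R$ and $\Phi\ge0$,
\begin{equation}\label{pairtrans}
\iint_\alpha\Phi(gx,gy)\,d_\alpha^{\tau-1}=\iint_\alpha\Phi(x,y)\sqrt{\Pi^{\lambda}_{gK}(x)\Pi^\lambda_{gK}(y)}\ d_\alpha^{\tau-1},\qquad\lambda=\rho+\tau\rho^\alpha .
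\end{equation}
On $\Sph^n$, the next lemma is contained in \cite[Lemma 2]{FKT}.

\begin{lemma}\label{lem:inv}
For every density $F$ on $X$ and every $g\in G$,
\[
\cE_\alpha[\sqrt{F^g}]=\cE_\alpha[\sqrt F]-\int F\ln\Pi^{\rho^\alpha}_{g^{-1}K}.
\]
In particular, $\cE[\sqrt F]-D(F)$ is invariant under push-forward, and it vanishes for $F=\Pi_z$.
\end{lemma}

\begin{proof}
We apply \eqref{pairtrans} with $g^{-1}$ and $\tau=0$ and expand the square. This gives
\[
\cE_\alpha[\sqrt{F^g}]=\cE_\alpha[\sqrt F]+\frac1{\gamma_\alpha}\iint_\alpha F(x)\,\frac{\sqrt{\omega(y)/\omega(x)}-1}{d_\alpha(x,y)}.
\]
The integral converges absolutely because $\omega$ is smooth. For $\tau>0$, the fiber integral of $d_\alpha(gx,\cdot)^{\tau-1}$ does not depend on $gx$. By \eqref{dtrans} this means that
\[
\int\Big(\Big(\frac{\omega(y)}{\omega(x)}\Big)^{\frac{1+\tau}2}-1\Big)d_\alpha(x,y)^{\tau-1}\,dy=\big(\omega(x)^{-\tau}-1\big)\iint_\alpha d_\alpha^{\tau-1}.
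\]
The right side tends to $-\gamma_\alpha\ln\omega(x)$ as $\tau\to0$, which proves the formula. The last assertion follows from \eqref{enttrans} and $\sum c_\alpha\rho^\alpha=\rho$.
\end{proof}

\subsection{A superharmonic seminorm}

Let $Q_\alpha=m_\alpha+2m_{2\alpha}$. The fibers of $X\to X_\alpha$ are spheres, on which $d_\alpha^{1/Q_\alpha}$ is a multiple of the chordal or the Kor\'anyi distance. Thus $d_\alpha\le1$ satisfies a quasi-triangle inequality, the set $\{y:d_\alpha(x,y)<r\}$ has measure comparable to $r$ for $r\le1$, and
\[
c\dist(x,y)\le d_\alpha(x,y)^{1/Q_\alpha}\le C\dist(x,y)^{1/2}.
\]
We fix $0<\theta<1$ with $\theta Q_\alpha<2$ for all $\alpha\in S$, and put
\[
\cI[u]=\sum_{\alpha\in S}\iint_\alpha\frac{|u(x)-u(y)|^2}{d_\alpha(x,y)^{1+\theta}} .
\]

\begin{lemma}\label{lem:pen}
There are $q>2$ and $c,C>0$, depending only on $G$ and $\theta$, with the following properties.
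\begin{enumerate}
\item[(i)] The space with norm $(\cI[u]+\|u\|_2^2)^{1/2}$ embeds compactly into $L^q(X)$. If $\cI[u]=0$, then $u$ is constant.
\item[(ii)] If $\cI[u]<\infty$, then $gK\mapsto\cI[u\circ g]$ is smooth, and its Laplacian at $o$ is at most $-c\,\cI[u]$.
\item[(iii)] If $F$ is a density on $X_J$ and $g=e^Y$ with $Y\in\fp$, $|Y|\le1$, then
\[
\cI[\sqrt{F^g}]^{1/2}\le(1+C|Y|)\,\cI[\sqrt F]^{1/2}+C|Y| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\sigma(k)=\|u(\cdot\,k)-u\|_{L^2(K)}$. This function is subadditive on $K$ and invariant under inversion. Writing $|l|=d_\alpha(P,lP)$ for $l\in K_\alpha$, we have
\[
\cI[u]=\sum_\alpha\int_{K_\alpha}\sigma(l)^2|l|^{-1-\theta}\,dl .
\]
We average the inequality $\sigma(l)\le\sigma(l')+\sigma(l^{-1}l')$ over $|l'|<|l|$ and obtain
\[
\sigma(l)^2\le C|l|^{-1}\int_{|l'|\le C|l|}\sigma(l')^2\,dl'\le C|l|^\theta\,\cI[u].
\]
The simple root spaces generate the Lie algebra of $N$, so the Lie algebras of the $K_\alpha$ generate $\mathfrak k$. By the quantitative form of Chow's theorem \cite{NSW}, there is an $n_0$ such that each $k$ near $e$ is a product of $n_0$ elements of $\bigcup K_\alpha$, all within distance $C\dist(k,e)^{1/n_0}$ of $e$. As $K$ is connected, it follows that $\sigma(k)\le C\dist(k,e)^{2s}\,\cI[u]^{1/2}$ on $K$ for some $s>0$. So $\cI$ controls the $H^s(K)$ seminorm, and (i) follows from the Sobolev and Rellich theorems.

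(ii) We use \eqref{pairtrans} with $\tau=-\theta$ and then \eqref{mean}. For $\lambda=\rho-\theta\rho^\alpha$ we have $\langle\lambda,\lambda-\rho\rangle=-\theta(1-\theta)|\rho^\alpha|^2<0$.

(iii) By \eqref{cocycle}, $\sqrt{F^g}=(\chi\sqrt F)\circ g^{-1}$ with $\|\chi-1\|_{C^1}\le C|Y|$. By \eqref{pairtrans}, composition with $g^{-1}$ increases $\cI$ at most by a factor $1+C|Y|$. It remains to use
\[
|(\chi u)(x)-(\chi u)(y)|\le\|\chi\|_\infty|u(x)-u(y)|+C|Y|\,|u(y)|\dist(x,y)
\]
for $u=\sqrt F$, together with the integrability of $\dist^2 d_\alpha^{-1-\theta}$ over the fibers.
\end{proof}

\section{A sharp entropy inequality}\label{sec:ent}

In this section we prove \eqref{bl} along with its dual form.

\begin{proposition}\label{prop:ent}
Assume \eqref{balance}. Then \eqref{bl} holds, and every density $F$ on $X_J$ satisfies
\begin{equation}\label{ent}
\sum_ja_jD(E_jF)\le D(F).
\end{equation}
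\end{proposition}

Let $\mathcal D$ be the set of densities $F$ on $X_J$ with $\cI[\sqrt F]<\infty$. For $\eta\ge0$, $\kappa>0$ and $0<\epsilon\le1$ we consider on $\mathcal D$ the functionals
\[
\cF_\eta(F)=(1+\eta)D(F)-\sum_ja_jD(E_jF),\qquad \cG(F)=\cF_\eta(F)+\kappa\ln\big(1+\epsilon\,\cI[\sqrt F]\big).
\]
The key step is the following lemma. It is essential that its constant does not depend on $\epsilon$.

\begin{lemma}[Rigidity of minimizers]\label{lem:rigid}
There is a $c_0>0$, depending only on $G$, $\theta$ and $a$, such that for $\kappa\le c_0\eta^2$ the only possible minimizer of $\cG$ on $\mathcal D$ is $F\equiv1$.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:rigid}}

Let $F$ be a minimizer. We set
\[
\iota=\cI[\sqrt F],\qquad \beta=\frac{\kappa\epsilon}{1+\epsilon\iota},\qquad U(z)=\int F\,\Pi_z,\qquad \xi=\nabla U(o).
\]
Note that $\beta(1+\iota)\le\kappa$. By minimality and the concavity of the logarithm,
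\begin{equation}\label{minimal}
\cF_\eta(\tilde F)-\cF_\eta(F)+\beta\big(\cI[\tilde F^{1/2}]-\iota\big)\ge0\qquad\text{for all }\tilde F\in\mathcal D .
\end{equation}

\emph{Step 1. Push-forward.} Let $\tilde F=F^g$ with $g=e^Y$, $Y\in\fp$. By \eqref{enttrans}, \eqref{balance} and \eqref{poisson},
\[
\cF_\eta(F^g)-\cF_\eta(F)=-\eta\int F\ln\Pi^{\rho_J}_{g^{-1}K}=\eta\langle\xi,Y\rangle+O(|Y|^2).
\]
We insert this and Lemma \ref{lem:pen}(iii) into \eqref{minimal}, and let $Y\to0$ in the direction of $-\xi$. This gives $\eta|\xi|\le C\beta(\iota+\sqrt\iota)$, and therefore
\begin{equation}\label{step1}
\eta^2|\xi|^2\le C\beta^2\iota(1+\iota)\le C\kappa\beta\iota .
\end{equation}

\emph{Step 2. Composition.} Now let $\tilde F=F\circ g/U(z)$ with $z=gK$. Besides $U$, we introduce the harmonic functions
\[
U_j(z)=\int (E_jF)\,\Pi_z,\qquad T(z)=\int F\Big((1+\eta)\ln F-\sum_ja_j\ln E_jF\Big)\Pi_z .
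\]
The last integral converges absolutely since $D(F)<\infty$. By \eqref{poisson},
\[
D(\tilde F)=\frac1U\int F\ln F\ \Pi_z-\ln U .
\]
Since $(E_jF)\circ g$ is a function on $X_{I_j}$, inequality \eqref{gibbs} gives
\[
D(E_j\tilde F)\ge\int\tilde F\ln\big((E_jF)\circ g\big)-\ln U_j=\frac1U\int F\ln (E_jF)\ \Pi_z-\ln U_j .
\]
We insert both relations into \eqref{minimal} and multiply by $U$. The result is
\[
T-\big(\cF_\eta(F)+\beta\iota\big)U-(1+\eta)U\ln U+\sum_ja_jU\ln U_j+\beta\,\cI[\sqrt F\circ g]\ \ge\ 0 .
\]
The left side vanishes at $z=o$, so its Laplacian there is nonnegative. The first two terms are harmonic. Since $U(o)=U_j(o)=1$, we have at $o$
\[
\Delta(U\ln U)=|\xi|^2,\qquad \Delta(U\ln U_j)=2\langle\xi,\nabla U_j\rangle-|\nabla U_j|^2\le|\xi|^2 .
\]
Together with Lemma \ref{lem:pen}(ii), this yields
\begin{equation}\label{step2}
c\beta\iota\le a|\xi|^2 .
\end{equation}

By \eqref{step1} and \eqref{step2}, $c\eta^2\iota\le aC\kappa\iota$. If $c_0<c/(aC)$, this forces $\iota=0$, and so $F\equiv1$. \qed

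\subsection{Proof of Proposition \ref{prop:ent}}

By Jensen's inequality, $0\le D(E_jF)\le D(F)$, so $\cF_\eta\ge0$ for large $\eta$. Let $\eta_0$ be the smallest $\eta\ge0$ for which $\cF_\eta\ge0$ on $\mathcal D$. We claim that $\eta_0=0$.

Suppose that $\eta_0>0$. By Jensen's inequality and Lemma \ref{lem:pen}(i), there is a $C_1$ such that
\[
D(F)\le\frac q{q-2}\ln\|\sqrt F\|_q^2\le C_1\ln\big(1+\cI[\sqrt F]\big)+C_1\qquad\text{on }\mathcal D .
\]
Put $\kappa=c_0\eta_0^2/4$ and choose $\eta\in(\eta_0/2,\eta_0)$ with $C_1(\eta_0-\eta)<\kappa$. Fix $\epsilon\in(0,1]$. Since $\cF_\eta\ge-(\eta_0-\eta)D$, the functional $\cG$ is bounded below, and $\cI[\sqrt{F_n}]$ is bounded along a minimizing sequence. A subsequence of $\sqrt{F_n}$ converges in $L^q$ and almost everywhere. All entropies converge along it, and $\cI$ is lower semicontinuous by Fatou's lemma. Hence $\cG$ has a minimizer.

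By Lemma \ref{lem:rigid}, $\cG\ge\cG(1)=0$. Letting $\epsilon\to0$, we find that $\cF_\eta\ge0$ on $\mathcal D$. This contradicts the choice of $\eta_0$, so \eqref{ent} holds on $\mathcal D$.

Now let the $f_j$ be smooth positive densities. Put $B=\int\prod f_j^{a_j}$ and $F=B^{-1}\prod f_j^{a_j}\in\mathcal D$. By \eqref{gibbs} and \eqref{ent},
\[
\ln B=\sum_ja_j\int(E_jF)\ln f_j-D(F)\le\sum_ja_jD(E_jF)-D(F)\le0 .
\]
This is \eqref{bl}, which extends to all nonnegative $f_j\in L^1$ by approximation and Fatou's lemma. Finally, let $F$ be any density with $D(F)<\infty$. Then \eqref{ent} follows from \eqref{gibbs} with $h=\prod(E_jF)^{a_j}$ and \eqref{bl}. \qed

\section{Classification of optimizers by a maximum principle}

In this section we complete the proof of Theorem \ref{thm:bl}. We do not need any regularity of the optimizers, nor even finiteness of their entropy. The tool is a Hilbert space version of the maximum principle in \cite{Bo}.

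\begin{lemma}[Strong maximum principle]\label{lem:bony}
Let $\delta\ge0$ be a weakly sequentially continuous $C^2$ function on a real Hilbert space. Let $V_1,\dots,V_d$ be $C^1$ vector fields with $\sum_i\delta''[V_i,V_i]\le0$ everywhere. Then an integral curve of $V_1$ that starts in $Z=\{\delta=0\}$ stays in $Z$ for small positive times.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:bony}}

The set $Z$ is weakly sequentially closed, so each $\varphi_1\notin Z$ has a nearest point $\varphi_0\in Z$. We claim that $V_i(\varphi_0)\perp\varphi_1-\varphi_0$ for all $i$.

Replacing $\varphi_1$ by the midpoint, we may assume that $\varphi_0$ is the only zero of $\delta$ in the closed ball with center $\varphi_1$ and radius $r=\|\varphi_1-\varphi_0\|$. For $\mu>0$ let $v(\varphi)=e^{-\mu\|\varphi-\varphi_1\|^2}-e^{-\mu r^2}$. For $\epsilon>0$, the weakly lower semicontinuous function $\delta-\epsilon v$ attains its minimum over the ball at some $\varphi_\epsilon$. The minimum is negative because $\delta'(\varphi_0)=0$. So $\varphi_\epsilon$ is an interior point and $\delta(\varphi_\epsilon)\le\epsilon$. As $\epsilon\to0$, the points $\varphi_\epsilon$ converge weakly to $\varphi_0$, and hence strongly, since $\varphi_0$ lies on the boundary of the ball. At $\varphi_\epsilon$ we have $\epsilon\sum v''[V_i,V_i]\le\sum\delta''[V_i,V_i]\le0$. In the limit,
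\[
2\mu\sum_i\langle V_i(\varphi_0),\varphi_1-\varphi_0\rangle^2\le\sum_i\|V_i(\varphi_0)\|^2 .
\]
Since $\mu$ is arbitrary, the claim follows.

Now let $\varphi(s)$ be the integral curve, and let $\varphi_0\in Z$ be nearest to $\varphi(s)$. By the claim, for small $s$ the upper right derivative of $\dist(\varphi(s),Z)^2$ is at most
\[
2\langle V_1(\varphi(s))-V_1(\varphi_0),\varphi(s)-\varphi_0\rangle\le C\dist(\varphi(s),Z)^2 .
\]
Gronwall's lemma completes the proof. \qed

\subsection{Equality in Theorem \ref{thm:bl}}

By \eqref{balance}, the functions $\Pi_z^{\rho_{I_j}}$ give equality. Conversely, let $G$ be simple, let $J\ne I_j\ne S$, and let $f_j$ be densities for which equality holds. Then $F=\prod f_j^{a_j}$ is a density. Replacing $f_j$ by $f_je^{s\psi}$ with bounded $\psi$ and differentiating at $s=0$, we find that $E_jF=f_j$. By invariance and Lemma \ref{lem:center}, we may assume that $F$ is centered. We have to show that $F\equiv1$.

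We use two facts repeatedly. The group $K$ acts irreducibly on $\fp$. A real analytic function on a connected manifold that vanishes on a set of positive measure vanishes identically.

\emph{Step 1. The deficit.} Let $\varphi$ range over the Sobolev space $H^r(X_J)$ with $2r>\dim X_J$, which embeds compactly into $C(X_J)$. Put $F_\varphi=Fe^\varphi/\int Fe^\varphi$ and
\[
\delta(\varphi)=\int F_\varphi\ln\frac{F_\varphi}F-\sum_ja_j\int E_jF_\varphi\,\ln\frac{E_jF_\varphi}{E_jF}=\int F_\varphi\ln\frac{F_\varphi}{\prod_j(E_jF_\varphi)^{a_j}} .
\]
Here and below, we integrate only over the sets where $F$ or $E_jF$ is positive. The first expression shows that $\delta$ is smooth and weakly sequentially continuous, and that $\delta(0)=0$. The second, with \eqref{gibbs} and \eqref{bl}, shows that $\delta\ge0$.

Let $b=\ln\Pi^{\rho_J}_z$, and let $b_j=\ln\Pi_z^{\lambda_j}$ with $\lambda_j=\rho_J-\rho_{I_j}$. By \eqref{derivatives}, $-\nabla^2b\ge0$, and at $(o,kP_J)$ its kernel is $k\cdot\fp_J\neq\fp$. By the two facts above, the operators
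\[
\sC=\int F_\varphi\,\nabla b\otimes\nabla b,\qquad \sH=-\int F_\varphi\,\nabla^2b
\]
are positive definite at every $z$. They have the same trace, since $e^b$ is harmonic. By Lemma \ref{lem:center} and strict concavity, there is a unique $z(\varphi)$ with
\begin{equation}\label{bary}
\int F_\varphi\,\nabla b=0\qquad\text{at }z=z(\varphi).
\end{equation}
It depends smoothly on $\varphi$, and $z(0)=o$. Let $Y_1,\dots,Y_d$ be a left invariant orthonormal frame on $AN\cong G/K$. We define smooth vector fields on $H^r(X_J)$ by
\[
V_i(\varphi)=\langle\nabla b,Y_i\rangle\big|_{z=z(\varphi)} .
\]

\emph{Step 2. The second variation.} Let $\psi$ be smooth with $\int F_\varphi\psi=0$. The curve $\varphi+\ln(1+s\psi)$ corresponds to the densities $F_\varphi(1+s\psi)$. Differentiating twice along it, we get
\[
\delta''[\psi,\psi]-\delta'[\psi^2]=\int F_\varphi\psi^2-\sum_ja_j\int\frac{(E_j(F_\varphi\psi))^2}{E_jF_\varphi}.
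\]
We sum this over $\psi=V_i(\varphi)$. The function $\sum V_i^2=4|\rho_J|^2$ is constant, so $\delta'$ annihilates it. Moreover, $\nabla b-\nabla b_j$ is constant on the fibers of $X_J\to X_{I_j}$ and has length $2|\rho_{I_j}|$. It is orthogonal to $\nabla b_j$, because $\lambda_j$ lies in the span of $I_j$. Finally, $|\rho_J|^2=\sum a_j|\rho_{I_j}|^2$ by \eqref{balance}. Therefore
\[
\sum_i\delta''[V_i,V_i]=-\sum_ja_j\int\frac{|E_j(F_\varphi\nabla b_j)|^2}{E_jF_\varphi}\le0 ,
\]
and Lemma \ref{lem:bony} applies, for every choice of the frame. Since $\delta''\ge0$ on $Z=\{\delta=0\}$, we also conclude that
\begin{equation}\label{fiber}
E_j(F_\varphi\nabla b_j)=0\qquad\text{at }z=z(\varphi),\text{ for all }\varphi\in Z\text{ and all }j .
\end{equation}

\emph{Step 3. We show that $\sC=\sH$ at $z(\varphi)$ for all $\varphi\in Z$.} By equivariance, we may carry out the computation with $z(\varphi)=o$. Along the integral curve of $V_1$ through $\varphi$, both \eqref{bary} and \eqref{fiber} hold. Differentiating \eqref{bary} gives $\dot z=\sH^{-1}\sC Y_1$. Differentiating \eqref{fiber}, and using \eqref{fiber} once more, gives $\sC_xY_1=\sH_x\dot z$ for almost every $x\in X_{I_j}$, where
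\[
\sC_x=E_j(F_\varphi\nabla b_j\otimes\nabla b_j)(x),\qquad \sH_x=-E_j(F_\varphi\nabla^2b_j)(x).
\]
The unit vector $Y_1$ is arbitrary and all four operators are symmetric. Hence
\begin{equation}\label{T}
\sH_x=\sT\sC_x\qquad\text{with }\sT=\sH\sC^{-1}.
\end{equation}

Let $x=kP_{I_j}$ with $k\in K$ and $E_jF(x)>0$. By analyticity, the range of $\sC_x$ is $k\cdot\mathfrak v_j$, where $\mathfrak v_j$ is the span of $K_{I_j}\cdot\lambda_j$. The function $z\mapsto E_j(F_\varphi b_j)(x)$ is invariant under the unipotent radical of $kP_{I_j}k^{-1}$, and by \eqref{fiber} it is critical at $o$. So its Hessian annihilates the tangent space $k\cdot\fp_{I_j}^\perp$ of the orbit of $o$. In other words, the range of $\sH_x$ lies in $k\cdot\fp_{I_j}$. Writing $\sT_k=k^{-1}\sT k$, we deduce from \eqref{T} that
\[
\sT_k\mathfrak v_j\subset\fp_{I_j}.
\]
This holds for a set of $k$ of positive measure, and hence for all $k\in K$.

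The space $\mathfrak v_j\cap\fa$ is invariant under the Weyl group of $I_j$. It therefore contains every simple root that occurs in $\lambda_j=\rho^{I_j}-\rho^J$. The $\lambda_j$ are nonzero and have nonnegative coefficients, and $\sum a_j\lambda_j=(a-1)\rho_J$. So every simple root occurs in some $\lambda_j$, and $\sT_k\fa\subset\sum_j\fp_{I_j}$. Since $G$ is simple, a dominant root $\beta$ involves all simple roots. Thus $\sT_k\fa\perp\fp_\beta$ for such $\beta$ and all $k$. Every root is $W$-conjugate to a dominant one, so $\sT_k\fa\subset\fa$ for all $k$.

Now let $I$ be the complement of one simple root. As $K_I$ fixes $\rho_I$, we have
\[
\sT_k\rho_I\in\bigcap_{l\in K_I}l\cdot\fa=\R\rho_I .
\]
So the orbit $K\cdot\rho_I$ consists of eigenvectors of $\sT$. This orbit is connected and spans $\fp$, and hence $\sT$ is a scalar. The scalar is one because $\sC$ and $\sH$ have the same trace.

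\emph{Step 4. Conclusion.} Let $\varphi(s)$ be the integral curve of $V_1$ starting at $0$, and let $z(s)=z(\varphi(s))$. By Step 3, $\dot z=Y_1$ for small $s\ge0$, and therefore $\varphi(s)=\ln\Pi^{\rho_J}_{z(s)}$. Now \eqref{bary} says that the gradient of $U(z)=\int F\,\Pi_z^{\rho_J}$ vanishes at $z(s)$. Since $U$ is analytic and $Y_1$ is arbitrary, $\nabla U$ vanishes on all one-parameter subgroups of $AN$. Thus $U\equiv1$.

By \eqref{poisson}, $\int F(ke^{s\rho}x)\,dx=1$ for all $k$ and $s$. As $s\to\infty$, $e^{s\rho}x\to P$ for almost every $x$, so the left side converges to $F(kP)$ in $L^1(K)$. Hence $F\equiv1$. \qed

\section{Proof of the main results}

It remains to deduce Theorems \ref{thm:ls} and \ref{thm:hls} from Proposition \ref{prop:ent} and the case of rank one. We quote the latter in the following form.

\begin{theorem}[\cite{Lieb,FL,CLZ1,CLZ2}]\label{thm:one}
Theorem \ref{thm:hls}, including the statement on equality, holds if $S=\{\alpha\}$. In this case $t_G=\tau_\alpha^*$.
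\end{theorem}

The exponent in those papers is $\lambda=(1-t)Q_\alpha$. Our range is $0<\lambda<Q_\alpha$ in the real and complex cases, $4<\lambda<Q_\alpha$ in the quaternionic case, and $12<\lambda<22$ in the octonionic case.

\subsection{Convexity of conditional entropies}

For a density $\mu$ on $X$ with $D(\mu)<\infty$, let
\[
e_I(\mu)=D(\mu)-D(E_I\mu).
\]
This is the mean entropy of the conditional densities of $\mu$ on the fibers of $X\to X_I$. In particular, $e_S(\mu)=D(\mu)$.

Every $\nu\in\fa^*$ has a unique representation $\nu=b\rho+\sum_Ib_I\rho^I$, in which $b\in\R$, $b_I>0$, and $I$ runs through a chain of nonempty proper subsets of $S$. Indeed, $b$ is the largest number for which $\nu-b\rho$ has nonnegative coefficients in the basis $S$. The largest set $I$ is the support of this difference, and so on. We define
\[
\Lambda_\mu(\nu)=b\,D(\mu)+\sum_Ib_I\,e_I(\mu).
\]

\begin{lemma}\label{lem:convex}
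The function $\Lambda_\mu$ is convex.
\end{lemma}

\begin{proof}
For a maximal chain $\cC=(\emptyset=I_0\subset I_1\subset\dots\subset I_r=S)$, the vectors $\rho^{I_1},\dots,\rho^{I_r}$ form a basis of $\fa^*$. Let $\ell_{\cC,\mu}$ be the linear function with $\ell_{\cC,\mu}(\rho^{I_k})=e_{I_k}(\mu)$. It agrees with $\Lambda_\mu$ on the cone $\Gamma_\cC=\R\rho+\sum_k\R_{\ge0}\rho^{I_k}$. Modulo $\R\rho$, these cones form a complete simplicial fan. So it suffices to check convexity across each wall.

A wall separates two chains that differ in one set. Say they contain $J\subset I'\subset I$ and $J\subset I''\subset I$, respectively, where $I'=J\cup\{\alpha'\}$, $I''=J\cup\{\alpha''\}$ and $I=I'\cup I''$. By \eqref{roots},
\[
\rho^I-\rho^J=a'(\rho^I-\rho^{I'})+a''(\rho^I-\rho^{I''})\qquad\text{with }a',a''>0 .
\]
Indeed, the three differences lie in the two-dimensional orthogonal complement of $J$ in the span of $I$, and the signs follow by pairing with $\alpha'$ and $\alpha''$. This is condition \eqref{balance} for the fibers of $X_J\to X_I$. We apply \eqref{ent} to the conditional densities of $E_J\mu$ on these fibers and integrate. This gives
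\[
e_I-e_J\ge a'(e_I-e_{I'})+a''(e_I-e_{I''}).
\]
For the chain $\cC$ containing $I'$, this says that $\ell_{\cC,\mu}(\rho^{I''})\le e_{I''}(\mu)$, which is the required convexity.
\end{proof}

Since $\Lambda_\mu$ is convex, it is the maximum of the functions $\ell_{\cC,\mu}$. This allows us to choose a reduced word for $w_0$ along which the entropies telescope.

\begin{lemma}\label{lem:word}
There is a reduced word $s_{\alpha_L}\cdots s_{\alpha_1}$ for $w_0$ with the following property. Put
\[
\nu_0=\rho,\qquad \nu_j=s_{\alpha_j}\nu_{j-1},\qquad n_j=\frac{\langle\nu_{j-1},\alpha_j\rangle}{\langle\rho,\alpha_j\rangle}>0 .
\]
If $\mu_0,\dots,\mu_L$ are densities of finite entropy with $E_{\alpha_j}\mu_{j-1}=E_{\alpha_j}\mu_j$ for all $j$, then
\begin{equation}\label{word}
D(\mu_0)+D(\mu_L)\le\sum_{j=1}^Ln_j\big(e_{\alpha_j}(\mu_{j-1})+e_{\alpha_j}(\mu_j)\big).
\end{equation}
\end{lemma}

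\begin{proof}
Suppose that $\nu_{j-1}\in W\rho\setminus\{-\rho\}$ has been constructed. Choose a maximal chain $\cC$ with $\nu_{j-1}=\sum_k b_k\rho^{I_k}\in\Gamma_\cC$, and define $\alpha_j$ by $I_1=\{\alpha_j\}$. By \eqref{roots},
\[
\langle\nu_{j-1},\alpha\rangle\le\langle\rho,\alpha\rangle\sum_kb_k\qquad\text{for all }\alpha\in S,
\]
with equality for $\alpha=\alpha_j$. The left side is positive for some $\alpha$, so $n_j=\sum b_k>0$. Thus the length increases at each step, and the procedure ends with $\nu_L=-\rho$ and a reduced word for $w_0$.

The vector
\begin{equation}\label{mid}
\bar\nu=\nu_{j-1}-n_j\rho^{\alpha_j}=\nu_j+n_j\rho^{\alpha_j}
\end{equation}
is of the form $\sum\bar b_k\rho^{I_k}$ with $\sum\bar b_k=0$. Hence $\ell_{\cC,\mu}(\bar\nu)=-\sum\bar b_kD(E_{I_k}\mu)$ depends only on $E_{\alpha_j}\mu$. It follows that
\begin{align*}
\Lambda_{\mu_{j-1}}(\nu_{j-1})&=\ell_{\cC,\mu_j}(\bar\nu)+n_je_{\alpha_j}(\mu_{j-1})\\
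&\le\Lambda_{\mu_j}(\nu_j)+n_j\big(e_{\alpha_j}(\mu_j)+e_{\alpha_j}(\mu_{j-1})\big).
\end{align*}
We sum over $j$ and use $\Lambda_\mu(\pm\rho)=\pm D(\mu)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ls}}

Let $\|u\|_2=1$, and assume first that $u$ is bounded and nonnegative. Let $\cA_{\alpha,\tau}$ be the operator that acts on each fiber of $X\to X_\alpha$ with a multiple of the kernel $d_\alpha^{\tau-1}$, normalized by $\cA_{\alpha,\tau}1=1$. On each fiber, Theorem \ref{thm:one} gives
\[
\|u\|_2^2-\|u\|_{2/(1+\tau)}^2\le\|u\|_2^2-\langle u,\cA_{\alpha,\tau}u\rangle=\frac{\iint|u(x)-u(y)|^2d_\alpha^{\tau-1}}{2\iint d_\alpha^{\tau-1}} .
\]
We divide by $\tau$, let $\tau\to0$ and integrate over $X_\alpha$. This gives $e_\alpha(u^2)\le\cE_\alpha[u]$. By Lemma \ref{lem:convex} and the homogeneity of $\Lambda_{u^2}$,
\[
D(u^2)=\Lambda_{u^2}(\rho)\le\sum_\alpha c_\alpha\Lambda_{u^2}(\rho^\alpha)=\sum_\alpha c_\alpha e_\alpha(u^2)\le\cE[u].
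\]
For general $u$, we apply this to $\min\{|u|,n\}$ and let $n\to\infty$.

By Lemma \ref{lem:inv}, the functions $\Pi_z^{1/2}$ give equality. Conversely, let $u$ be an optimizer with $\cE[u]<\infty$. Then so is $|u|$, and $u$ does not change sign on almost every fiber of each $X\to X_\alpha$. By Lemmas \ref{lem:center} and \ref{lem:inv}, some push-forward $F$ of $u^2$ is centered and optimal. Put $z=gK$ and $U(z)=\int F\,\Pi_z$. Inequality \eqref{ls} for $\sqrt F\circ g$ reads
\[
\cE[\sqrt F\circ g]-\int F\ln F\ \Pi_z+U\ln U\ge0 ,
\]
with equality at $z=o$. The second term is harmonic, and $\Delta(U\ln U)=|\nabla U|^2=0$ at $o$. So the first term has nonnegative Laplacian at $o$. By \eqref{pairtrans} and \eqref{mean}, this means that
\[
\sum_\alpha\frac{c_\alpha}{2\gamma_\alpha}\iint_\alpha\frac{|\sqrt F(x)-\sqrt F(y)|^2}{d_\alpha(x,y)}\,|k\cdot\rho-k'\cdot\rho|^2\le0,\qquad x=kP,\ y=k'P .
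\]
As $\rho$ is regular, $k\cdot\rho\ne k'\cdot\rho$ for $x\neq y$. Thus $\cI[\sqrt F]=0$ and $F\equiv1$, which shows that $|u|=\Pi_z^{1/2}$ for some $z$. Finally, $\cI[\operatorname{sgn}u]=0$, so the sign of $u$ is constant. \qed

\subsection{Proof of Theorem \ref{thm:hls}}

Let $\cA$ be the operator with kernel $d^{t-1}/\mathbf c(t\rho)$. This is the standard intertwining operator for $w_0$ on the spherical principal series with parameter $t\rho$, in the compact picture and normalized by $\cA1=1$. Such operators factor along any reduced word; see \cite{Sch} or \cite[Chapter VII]{Kn}. For the word from Lemma \ref{lem:word}, the factorization is
\begin{equation}\label{factor}
\cA=\cA_{\alpha_L,\tau_L}\cdots\cA_{\alpha_1,\tau_1},\qquad\tau_j=tn_j .
\end{equation}
The assumption $t<t_G$ ensures that $0<\tau_j<\tau^*_{\alpha_j}$.

\emph{Step 1. The inequality.} We may assume that $f$ and $h$ are bounded and $\|f\|_p=\|h\|_p=1$. Let $\pi_0$ be the law of the Markov chain $x_0,\dots,x_L$ in which $x_0$ is uniform and the $j$-th transition operator is $\cA_{\alpha_j,\tau_j}$. Every $x_j$ is then uniform. With $B=\langle h,\cA f\rangle$, the measure $\pi=B^{-1}f(x_0)h(x_L)\,\pi_0$ is again the law of a Markov chain.

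Let $\mu_j$ be the density of $x_j$ under $\pi$. Since $x_{j-1}$ and $x_j$ lie in the same fiber, $E_{\alpha_j}\mu_{j-1}=E_{\alpha_j}\mu_j$. Let $D_*$ be the entropy of $\pi$ relative to $\pi_0$, and let $D_j$ be the corresponding relative entropy of the pair $(x_{j-1},x_j)$. By \eqref{gibbs} and the Markov property,
\begin{equation}\label{chain}
D_*\le\frac{1+t}2\big(D(\mu_0)+D(\mu_L)\big)-\ln B,\qquad D_*=\sum_{j=1}^LD_j-\sum_{j=1}^{L-1}D(\mu_j).
\end{equation}

We condition the pair $(x_{j-1},x_j)$ on its fiber and denote the conditional marginal densities by $\mu'$ and $\mu''$. We apply \eqref{gibbs} with the function $(\mu'(x)\mu''(y))^{(1+\tau_j)/2}$, whose integral against the conditioned $\pi_0$ is at most one by Theorem \ref{thm:one}. After averaging over the fibers, we obtain
\begin{equation}\label{link}
\begin{split}
D_j&\ge D(E_{\alpha_j}\mu_j)+\frac{1+\tau_j}2\big(e_{\alpha_j}(\mu_{j-1})+e_{\alpha_j}(\mu_j)\big)\\
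&=\frac12\big(D(\mu_{j-1})+D(\mu_j)\big)+\frac{tn_j}2\big(e_{\alpha_j}(\mu_{j-1})+e_{\alpha_j}(\mu_j)\big).
\end{split}
\end{equation}
Summing over $j$ and using \eqref{word}, we find $D_*\ge\frac{1+t}2(D(\mu_0)+D(\mu_L))$. Hence $B\le1$, which is \eqref{hls}. By the covariance of $d$, equality holds for $f=h=\Pi_z^{1/p}$.

\emph{Step 2. Optimizers have finite entropy.} The kernel of $\cA_{\alpha,\tau}$ is in weak $L^{1/(1-\tau)}$ on the fibers. For small $\epsilon>0$, the weak Young inequality therefore allows us to replace the two exponents $\frac{1+\tau_j}2$ above by $\frac{1+\tau_j}2\mp\epsilon$, at the cost of an additive constant. This adds $\epsilon(D(\mu_j)-D(\mu_{j-1}))-C$ to the right side of \eqref{link}, and the entropies telescope. So Step 1 also shows that $\cA$ is bounded from $L^r$ to $L^s$, where
\[
1/r=1/p-\epsilon,\qquad 1/s=1/p'-\epsilon .
\]
We take $\epsilon$ so small that $r<p'$.

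Now let $f,h$ be optimizers with $\|f\|_p=\|h\|_p=1$. Equality in H\"older's inequality gives $\cA f=h^{p-1}$ and $\cA h=f^{p-1}$. Thus $v=f^{p-1}\in L^{p'}$ solves
\[
v=\cA\big(h^{2-p}\cA(f^{2-p}v)\big),\qquad\text{where }f^{2-p},h^{2-p}\in L^{1/t}.
\]
The operator $w\mapsto\cA(Vw)$ has norm at most $C\|V\|_{1/t}$ on both $L^{p'}$ and $L^s$. We split $f^{2-p}$ into a bounded part and a part that is small in $L^{1/t}$. The equation becomes $v=\mathcal Kv+v_0$, where $v_0\in L^s$ and $\mathcal K$ has norm less than one on both spaces. Hence $v\in L^s$, so $f^p$ has finite entropy. The same holds for $h^p$.

\emph{Step 3. Equality.} For the optimizers $f,h$ we have $\mu_0=f^p$ and $\mu_L=h^p$. By Step 2, $D_*<\infty$, and so all entropies in Step 1 are finite. Since $B=1$, equality holds in \eqref{word} and in \eqref{link} for every $j$.

By the equality statement in Theorem \ref{thm:one}, on almost every fiber of positive mass the densities $\mu'$ and $\mu''$ coincide and are Poisson kernels of that fiber. So all $\mu_j$ are equal to one density $\mu$. Every simple root occurs among the $\alpha_j$, so Lemma \ref{lem:inv}, applied on the fibers, gives $\cE_\alpha[\sqrt\mu]=e_\alpha(\mu)$ for all $\alpha\in S$.

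By \eqref{mid}, $\sum n_j\rho^{\alpha_j}=\rho$. Thus the $n_j$ with $\alpha_j=\alpha$ add up to $c_\alpha$, and equality in \eqref{word} becomes
\[
D(\mu)=\sum_\alpha c_\alpha e_\alpha(\mu)=\cE[\sqrt\mu].
\]
By Theorem \ref{thm:ls}, $f^p=h^p=\mu=\Pi_z$ for some $z\in G/K$. \qed

\end{document}
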